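\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Leech}{\Lambda_{24}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\e}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\newcommand{\Modd}{M^{\mathrm{odd}}}

\title{The Leech lattice and Rankin's constant in rank two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every lattice of covolume one in $\R^{24}$ has a rank-two
sublattice of determinant at most $12$, and one of determinant less than $12$
unless it is the Leech lattice. Thus Rankin's constants $\gamma_{24,2}$ and
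$\gamma_{24,22}$ equal $12$. To our knowledge these are the first values of
$\gamma_{n,k}$ with $2\le k\le n-2$ determined above dimension eight. The
theorem contains the result of Cohn and Kumar that the Leech lattice is the
unique densest lattice in $\R^{24}$. The proof counts short vectors with
weights in two ways. A $196560$ auxiliary function of Zhang and Yang, with an
explicit parameter, gives a lower bound. A three-point inequality, obtained by
summing a positive definite kernel over the corners of lattice triangles,
gives a matching upper bound.
\end{abstract}

\maketitle

\section{Introduction and main results}

The \emph{norm} of a vector is its squared length, and the \emph{determinant}
of a lattice is that of a Gram matrix. For a lattice $L\subset\R^n$, let
$d_k(L)$ be the least determinant of a sublattice of rank $k$. Rankin
\cite{Rankin} introduced the constants
\[
 \gamma_{n,k}:=\max\{d_k(L):L\subset\R^n\text{ has covolume }1\}.
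\]
They satisfy $\gamma_{n,k}=\gamma_{n,n-k}$, and $\gamma_{n,1}$ is Hermite's
constant. Up to this symmetry, the values known to us with $2\le k\le n-2$ are
$\gamma_{4,2}$ \cite{Rankin}, the four constants
$\gamma_{6,2},\gamma_{8,2},\gamma_{8,3},\gamma_{8,4}$ \cite{SWO}, and
$\gamma_{5,2}$ \cite{Li}.

Cohn and Kumar \cite{CK} proved that $\gamma_{24,1}=4$, attained only by the
Leech lattice $\Leech$. In rank two, Chew and Oggier \cite{CO} record the
bounds $12\le\gamma_{24,2}\le16$. We close this gap.

\begin{theorem}[Rankin's constant in dimension $24$]\label{thm:main}
Every lattice $L\subset\R^{24}$ of covolume $1$ satisfies $d_2(L)\le12$, with
equality if and only if $L$ is isometric to $\Leech$. In particular,
$\gamma_{24,2}=12$.
\end{theorem}

Equivalently, every flat $24$-torus of volume $1$ contains a totally geodesic
$2$-torus of area at most $2\sqrt3$. We deduce the theorem from a statement
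about short vectors.

\begin{theorem}\label{thm:local}
Let $L\subset\R^{24}$ be a lattice of covolume $1$ such that
\begin{enumerate}
\item[(i)] every nonzero vector has norm at least $13/4$;
\item[(ii)] any two independent vectors of norm less than $5$ have Gram
determinant at least $12$.
\end{enumerate}
Then $L$ is isometric to $\Leech$.
\end{theorem}

\begin{corollary}\label{cor:main}
One has $\gamma_{24,22}=12$, attained only by $\Leech$. Every other lattice of
covolume $1$ in $\R^{24}$ has a rank-two sublattice of determinant less than
$12$ that contains a nonzero vector of norm less than $4$.
\end{corollary}

The condition $d_2(L)\ge12$ constrains triples of points, and it does not
directly exclude vectors of norm less than $4$. In place of the
sphere-packing function of \cite{CKMRV17}, we therefore use a function of the
kind conjectured in \cite{CK} and constructed by Zhang and Yang \cite{ZY}.
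Such a function $g$ has $g(2)=1$ and gives
\begin{equation}\label{eq:count}
 \sum_{x\in L\setminus\{0\}}g(x)\ge196560
\end{equation}
for every lattice of covolume $1$.

The proof has three steps. Section~\ref{sec:kissing} shows that (i) and (ii)
force a sharp upper bound on a weighted number of short vectors.
Section~\ref{sec:function} makes one of the functions $g$ explicit and bounds
it from above. Section~\ref{sec:compare} shows that the weight dominates $g$,
with contact only at the norms of $\Leech$.

\section{A weighted kissing inequality}\label{sec:kissing}

For $13/4\le m<5$, put
\[
 u(m):=\min\{5-m,\,1.58\}^{10/3},\qquad v(m):=(4/m)^{10},\qquad
 w:=2uv-\frac{u^2(46+v^2)}{47}.
\]
All three functions equal $1$ at $m=4$. In this section $L\subset\R^{24}$
satisfies (i) and (ii), and $\mathcal S$ contains one vector from each pair
$\pm x\in L$ with $0<|x|^2<5$. By (i), distinct elements of $\mathcal S$ are
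independent.

\begin{proposition}\label{prop:kissing}
One has
\[
 \sum_{x\in\mathcal S}w(|x|^2)\le
 98280+0.004\cdot\#\{x\in\mathcal S:|x|^2<3.76\}.
\]
\end{proposition}

\subsection{The kernel}

For $x,x'\in\mathcal S$ with norms $m,m'$ and angle $\theta$, set
\begin{gather*}
 y:=\tfrac43\sin^2\theta,\qquad Q(y):=(4-3y)(5-4y)^2\ge0,\\
 K(x,x'):=Q(y)\,u(m)u(m')\bigl(46-47y+v(m)v(m')\bigr).
\end{gather*}
For $x\ne x'$, condition (ii) says that $16/(mm')\le y$. Hence
\begin{equation}\label{eq:vv}
 v(m)v(m')\le y^{10}.
\end{equation}

With $t=\cos\theta$, we have $Q=\frac{1024}9t^2(t^2-\frac1{16})^2$ and
$46-47y=\frac{188}3(t^2-\frac{25}{94})$. In terms of the monic Gegenbauer
polynomials $C_j(t)$ of the sphere $S^{23}$,
\begin{align*}
 t^2(t^2-\tfrac1{16})^2
 &=C_6+\tfrac{11}{32}C_4+\tfrac{55}{1792}C_2+\tfrac{235}{559104},\\
 t^2(t^2-\tfrac1{16})^2(t^2-\tfrac{25}{94})
 &=C_8+\tfrac{1309}{3384}C_6+\tfrac{4797}{102272}C_4+\tfrac{135}{84224}C_2.
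\end{align*}
Each $C_j$ is a positive semidefinite kernel, and the constant term of $Q$ in
this basis is $4700/98280$. Therefore
\[
 \sum_{x,x'\in\mathcal S}K(x,x')
 \ge\frac{4700}{98280}\Bigl(\sum_{\mathcal S}uv\Bigr)^2
 \ge4700\Bigl(2\sum_{\mathcal S}uv-98280\Bigr).
\]
Since $K(x,x)=100u^2(46+v^2)$, this becomes
\begin{equation}\label{eq:delsarte}
 \sum_{x\in\mathcal S}w(|x|^2)\le98280+\frac1{2350}\sum_{\{x,x'\}}K(x,x'),
\end{equation}
where the last sum is over unordered pairs of distinct elements.

The kernel is positive at some pairs with angle less than $\pi/3$. Such a pair
forms one corner of a lattice triangle with three short sides. We show that
the other two corners compensate for it.

\subsection{Cancellation in a triangle}

\begin{lemma}\label{lem:angle}
For $0.65\le y<5/4$ and $s=\sqrt{4-3y}$,
\[
 Q(y)(46-47y+y^{10})\le\tfrac{74}3(5-4y)^{10/3}(s-1).
\]
\end{lemma}

\begin{proof}
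Let $h=1+y+\dots+y^9$, which is less than $34$ on this interval. We have
$46-47y+y^{10}=\frac13(s^2-1)(47-h)$. So the left side equals the right side
multiplied by
\[
 R(y):=\frac{s^2(s+1)(47-h)}{74(5-4y)^{4/3}}.
\]
Since $R(1)=1$ and $s-1$ has the sign of $1-y$, it suffices to show that $R$
increases. Now $\frac14(5-4y)R'/R=\frac43-\varphi-\psi$, where
\[
 \varphi=\frac{3(5-4y)}{4(4-3y)}\Bigl(1+\frac{s}{2s+2}\Bigr),\qquad
 \psi=\frac{(5-4y)h'}{4(47-h)}.
\]
The function $\varphi$ decreases. For $y\le1$ the function $\psi$ increases,
because $(5-4y)h'=\sum_{j=0}^8(j+5)y^j-36y^9$ has derivative at least $60y^8$.
Thus $[0.65,1]$ is covered by
\[
 \varphi(0.65)+\psi(0.8)<1.31,\quad
 \varphi(0.8)+\psi(0.9)<1.31,\quad
 \varphi(0.9)+\psi(1)<1.33.
\]
For $y=1+\delta\ge1$ we have $\varphi\le15/16$. Expanding and discarding the
terms of degree at least four, which are nonpositive, gives
\[
 (5-4y)h'+1.56h\le60.6+130.2\delta-142.8\delta^2-1184.4\delta^3<73.
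\]
Since $73<1.56\cdot47$, we get $\psi<0.39$, and again $\varphi+\psi<4/3$.
\end{proof}

\begin{lemma}[Triangle inequality for the kernel]\label{lem:triangle}
If $x_1,x_2,x_3\in\mathcal S$ satisfy $x_1\pm x_2\pm x_3=0$ for some signs,
then
\[
 K(x_1,x_2)+K(x_1,x_3)+K(x_2,x_3)\le0.
\]
\end{lemma}

\begin{proof}
The three vectors are the sides of a triangle, with norms
$m_1\le m_2\le m_3$, say. It is acute, since $m_3<5<m_1+m_2$. Let $\theta_i$
be the angle opposite $x_i$, and put $y_i=\frac43\sin^2\theta_i$ and
$s_i=2\cos\theta_i$. The law of sines gives $m_i=ry_i$ for a common $r$, and
(ii) reads $r^2y_1y_2y_3\ge16$.

Write $s_1=1+\delta$, so that $\delta\ge0$. Comparison with the isosceles
triangle of apex angle $\theta_1$ gives
\[
 y_1=\tfrac13(1-\delta)(3+\delta),\qquad
 y_2y_3\le(1+\delta/3)^2,\qquad y_3\ge1+\delta/3.
\]
Hence $y_1y_2y_3\le1-\frac23\delta^2-\frac8{27}\delta^3$, and
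\begin{equation}\label{eq:r}
 r-4\ge\tfrac43\delta^2(1+\tfrac49\delta).
\end{equation}
In particular $4\le r\le m_3<5$, so $0.65\le y_i<5/4$. By \eqref{eq:vv} and
Lemma~\ref{lem:angle}, the sum of the three kernel values is at most
\[
 \tfrac{74}3\,u(m_1)u(m_2)u(m_3)\sum_i\omega_i(s_i-1),\qquad
 \omega_i:=\frac{(5-4y_i)^{10/3}}{u(m_i)}.
\]
If $m_i\ge3.42$, then $\omega_i=\Omega(y_i)$, where
\[
 \Omega(y):=\Bigl(1-\frac{(r-4)y}{5-4y}\Bigr)^{-10/3}
\]
is nondecreasing on $[0,y_3]$. This applies to $i=2,3$, because
$m_2\ge\sqrt{12}$ by (ii).

We claim that
\begin{equation}\label{eq:omega}
 \omega_1\le\tfrac12\bigl(\Omega(1)+\omega_3\bigr).
\end{equation}
This is clear if $m_1\ge3.42$. Otherwise
$\omega_1=((5-4y_1)/1.58)^{10/3}$. By convexity of $z\mapsto(1-z)^{-10/3}$,
it then suffices to show that
\[
 (5-4y_1)\Bigl(1-\frac{r-4}2\Bigl(1+\frac{y_3}{5-4y_3}\Bigr)\Bigr)\le1.58.
\]
We have $y_3/(5-4y_3)\ge(3+\delta)/(3-4\delta)\ge
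1+\frac53\delta+\frac{20}9\delta^2$. With \eqref{eq:r}, this bounds the left
side by
\[
 f(\delta):=\tfrac13(1+2\delta)(3+2\delta)
 \bigl(1-\tfrac43\delta^2(1+1.27\delta+1.48\delta^2)\bigr).
\]
For $\delta\ge0$, the function $f$ is positive only on a subinterval of
$[0,0.6]$, where it is log-concave. As $f(0.3)<1.572$ and
$0<(\log f)'(0.3)<0.01$, we get $f<1.58$. This proves \eqref{eq:omega}.

Concavity of the cosine gives $\sum_i(s_i-1)\le0$, and monotonicity of
$\Omega$ gives $\omega_2(s_2-1)\le\Omega(1)(s_2-1)$. Using \eqref{eq:omega}
and $s_3\le s_2$, we conclude that
\[
 \sum_i\omega_i(s_i-1)\le\Omega(1)\sum_i(s_i-1)
 +\frac{\omega_3-\Omega(1)}2(s_1+2s_3-3)\le0.\qedhere
\]
\end{proof}

\subsection{Summation over pairs}

\begin{proof}[Proof of Proposition~\ref{prop:kissing}]
Let $x\ne x'$ in $\mathcal S$. The norms of $x+x'$ and $x-x'$ add up to at
least $13$, so at most one is less than $5$. The pairs for which one is less
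than $5$ therefore fall into disjoint groups of three, as in
Lemma~\ref{lem:triangle}. Their total contribution to \eqref{eq:delsarte} is
nonpositive.

For any other pair, change a sign so that $\theta\le\pi/2$. Then $x-x'$ is
strictly the longest side of the triangle with vertices $0,x,x'$, so $y>1$.
Suppose that $K(x,x')>0$, and put $y_0=16/(mm')\le y$. Then
$y_0^{10}>47y-46$, so $y_0>1$. By convexity $z^{10}\le47z-46$ on $[1,1.31]$,
so $y_0>1.31$. Thus the smaller of $m,m'$ is less than $3.5$, and by (i) the
larger is less than $3.76$. Since $1.31<y\le4/3$,
\[
 K(x,x')\le\tfrac{0.07}{9}\cdot1.58^{20/3}\cdot1.1<0.2.
\]

Let $N$ be the number of elements of $\mathcal S$ of norm less than $3.5$. By
(ii), two of them satisfy $\cos^2\theta\le1/49$. The Gram matrix of their unit
vectors has trace $N$ and rank at most $24$, so $N^2/24\le N+N(N-1)/49$.
Hence $N\le46$. Each vector of norm less than $3.76$ is therefore the longer
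member of at most $46$ of the positive pairs just considered. Finally,
$46\cdot0.2/2350<0.004$.
\end{proof}

\section{An explicit auxiliary function}\label{sec:function}

Let $a_2,b_2$ be the radial Schwartz functions on $\R^{24}$ from the
interpolation basis of \cite{CKMRV22}. They and their Fourier transforms have
vanishing values and radial derivatives at all radii $\sqrt{2n}$, $n\ge2$,
except that $a_2(2)=b_2'(2)=1$. Put
\[
 \sigma:=\frac{230}{47},\qquad g:=a_2-4\sigma b_2,\qquad G(m):=g(\sqrt m).
\]
The parameter is chosen so that $G'(4)=-\sigma=w'(4)$. As in \cite{ZY},
Poisson summation over $\Leech$ gives
\begin{equation}\label{eq:poisson}
 \widehat g(0)-g(0)=196560.
\end{equation}
Zhang and Yang prove that $a_2-Cb_2$ has nonnegative Fourier transform for all
sufficiently large $C$. We need this at $C=4\sigma$, together with a majorant.

\begin{proposition}\label{prop:g}
One has $\widehat g\ge0$. Moreover, for $\eps\ge-3/4$,
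\begin{equation}\label{eq:majorant}
 G(4+\eps)\le S(\eps)\,\e^{-\pi\eps}P(\eps),
\end{equation}
where $S(\eps):=\sin^2(\pi\eps/2)/(\pi\eps/2)^2$ and
\[
 P(\eps):=1-(\sigma-\pi)\eps+\eps^2c(\eps),\qquad
 c(\eps):=\frac{1.282}{2+\eps}+\frac{1.728}{(2+\eps)^2}-0.26-0.1\eps.
\]
\end{proposition}

\subsection{Modular notation and the integral formulas}

We regard the Eisenstein series $E_k$, the discriminant $\Delta$, and
$U=\theta_3^4$, $V=\theta_2^4$, $W=\theta_4^4$ as power series in
$X=\e^{\pi\mathrm iz}$. Let $\Phi=E_4^3+1800\Delta$ and
$\ell=\log(V/(XU))=4\log2-8X+12X^2-\cdots$. Define
\begin{align*}
 A:={}&\tfrac\sigma{72}\bigl(E_4^4-3528\Delta E_4+E_2^2\Phi-2E_2E_{14}\bigr)\\
 &-\tfrac1{12}\bigl(E_4^4-2163\Delta E_4+1155\Delta E_2^2-E_2E_{14}\bigr),\\
 B_1:={}&E_{14}-2310\Delta E_2+\tfrac\sigma3(E_2\Phi-E_{14}),
 \qquad B_0:=6930\Delta-\sigma\Phi,\\
 M:={}&\tfrac13\bigl((E_4^3-320\Delta)W-E_{10}(U^2-V^2)\bigr)-E_{14}\ell\\
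 &-\tfrac13(\sigma-4\log2)\bigl(2(E_4^3-960\Delta)W+E_{10}(U^2-V^2)\bigr).
\end{align*}
For $T>0$, with all series evaluated at $X=\e^{-T}$, define $F_\pm(T)$ by
\begin{equation}\label{eq:infinity}
 \Delta^2F_\pm=-T^2A+\tfrac12(TB_1+B_0)\pm\tfrac12(TE_{14}+M).
\end{equation}
We use the integral formulas of \cite[Proposition~5.4]{CKMRV22}, with the
kernels computed in \cite[Proposition~4.1]{ZY}. After the substitutions
$z=\mathrm iT/\pi$ and $z^{-2}E_2(-1/z)=E_2(z)-6/T$, they state that
\begin{equation}\label{eq:laplace}
\begin{aligned}
 g(\sqrt m)&=\frac4{\pi^2}\sin^2\frac{\pi m}2
 \int_0^\infty F_+(T)\e^{-mT}\dd T&&(m>4),\\
 \widehat g(\sqrt m)&=\frac4{\pi^2}\sin^2\frac{\pi m}2
 \int_0^\infty F_-(T)\e^{-mT}\dd T&&(m>2).
\end{aligned}
\end{equation}
Let $\Modd$ be the odd part of $M$. The odd parts of $W$, $U^2-V^2$ and $\ell$
are $-V/2$, $(U^2-W^2)/2$ and $\frac12\log(W/U)$. The transformed formulas in
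\cite[Section~5.1]{ZY} therefore read
\begin{equation}\label{eq:zero}
 F_\pm(T)=\mp\Bigl(\frac T\pi\Bigr)^{10}
 \frac{\Modd(\xi)\pm\pi^2A(\xi)}{\Delta(\xi)^2},\qquad \xi=\e^{-\pi^2/T}.
\end{equation}

\subsection{Coefficients and tails}

Multiplying the series gives Table~\ref{tab:coefficients} and, to the same
precision,
\[
 \Modd=2.57701\cdot10^6X^5-6.84245\cdot10^6X^7-5.40105\cdot10^9X^9+O(X^{11}).
\]
The series $A,B_1,B_0,E_{14}$ are even.

\begin{table}[ht]
\centering\small
\caption{Even coefficients, to six significant digits. Zeros are exact.}
\label{tab:coefficients}
\begin{tabular}{@{}lrrrrr@{}}
\toprule
&$X^0$&$X^2$&$X^4$&$X^6$&$X^8$\\
\midrule
$A$&$0$&$0$&$0$&$1.65473\cdot10^6$&$-6.32463\cdot10^7$\\
$B_1$&$1$&$1776.64$&$358197$&$4.51787\cdot10^7$&$9.75690\cdot10^8$\\
$B_0$&$-\sigma$&$-5401.91$&$-832243$&$-8.34425\cdot10^7$&$-1.93987\cdot10^9$\\
$E_{14}$&$1$&$-24$&$-196632$&$-3.82638\cdot10^7$&$-1.61081\cdot10^9$\\
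$M$&$-\sigma$&$925.763$&$435311$&$6.99539\cdot10^7$&$3.22216\cdot10^9$\\
\bottomrule
\end{tabular}
\end{table}

For the tails, use the submultiplicative norm
$\|\sum c_nX^n\|=\sum|c_n|5^{-n}$. The standard expansions give
\begin{gather*}
 \|E_2\|<2.082,\quad\|E_4\|<14.54,\quad\|E_6\|<57.2,\quad\|\Delta\|<0.1,\\
 \|W\|<3.88,\quad\|U^2-V^2\|<30,\quad\|\ell\|<5.
\end{gather*}
After collecting like terms in the definitions, we obtain
\[
 \|A\|<3100,\quad\|B_1\|<19200,\quad\|B_0\|<16700,\quad
 \|E_{14}\|<12100,\quad\|M\|<10^5.
\]
For $0\le X\le1/5$, the terms of degree at least $n$ in a series $f$ sum to at
most $\|f\|(5X)^n$ in absolute value. Hence, for $T\ge\pi$, the terms of degree
at least $10$ in \eqref{eq:infinity} are bounded by
\begin{equation}\label{eq:tail}
 14000\,T^2(5X)^{10}<8800X^4.
\end{equation}
Similarly, for $\xi\le\e^{-\pi}$,
\begin{equation}\label{eq:tailzero}
 \bigl|\xi^{-5}(\Modd\pm\pi^2A)-2.577\cdot10^6\mp1.633\cdot10^7\xi\bigr|
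 \le100+8.6\cdot10^7\xi^2.
\end{equation}
For the upper sign, the lower bound in \eqref{eq:tailzero} holds without the
term $100$, since both leading coefficients were rounded down. Finally,
$D:=\Delta^2/X^4=\prod_n(1-X^{2n})^{48}$ satisfies
\begin{equation}\label{eq:D}
 0<D<1,\qquad0\le D-1+48X^2\le1120X^4\qquad(0<X\le\e^{-\pi}).
\end{equation}
Indeed, $D=1-48X^2+1080X^4+\cdots$, and comparison with
$\prod_n(1+X^{2n})^{48}$ bounds the remainder by $21000X^6$.

\subsection{Bounds for the integrands}

Put $H(T):=\e^{-4T}F_+(T)$. Let $p(T)=p_1(T-T_0)$ be the coefficient of $X^2$
in $\Delta^2F_-$, so that $p_1=900.31\ldots$ and $T_0=3.514\ldots$.

\begin{lemma}\label{lem:kernel}
For $0<T\le\pi$ one has $F_-(T)>0$ and
\begin{equation}\label{eq:small}
 -H(T)\ge(T/\pi)^{10}\e^{-4T}(2.577\cdot10^6\xi+1.26\cdot10^7\xi^2).
\end{equation}
For $T\ge\pi$ one has
\begin{equation}\label{eq:large}
 H(T)\le T-\sigma+(925T-2220)\e^{-2T},\qquad
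 F_-(T)\ge\max\{0,p(T)\e^{2T}\}.
\end{equation}
\end{lemma}

\begin{proof}
The assertions for $T\le\pi$ follow from \eqref{eq:zero},
\eqref{eq:tailzero} and $D<1$.

Let $T\ge\pi$. In $DH=\Delta^2F_+$, the coefficient of $X^6$ is less than
$-1.22\cdot10^7$, the terms of degrees $7$ and $9$ are negative, and the term
of degree $8$ is at most $6.33\cdot10^7T^2X^8<2200X^4$. With \eqref{eq:tail},
\[
 DH\le T-\sigma+(876.32T-2238)X^2+(80783T-187466)X^4
 +1288508X^5-1.22\cdot10^7X^6.
\]
Let $\overline H$ be the claimed bound for $H$. By \eqref{eq:D},
$D\overline H\ge(1-48X^2)\overline H-2000X^4$. Subtracting,
\[
 \frac{D(\overline H-H)}{X^4}\ge
 255\e^{2T}-125183T+292026-1288508\e^{-T}+1.22\cdot10^7\e^{-2T}.
\]
The right side exceeds $2000$ at $T=\pi$, and its derivative exceeds
$273000-125183-46000>0$. Thus $H\le\overline H$.

In $\Delta^2F_-$, the terms of degrees $7$, $8$ and $9$ are positive. Hence
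\[
 X^{-4}(\Delta^2F_--pX^2)\ge277414T-633778-1288508X+c_6X^2-8800,
\]
where $c_6=-1.65473\cdot10^6T^2+4.17212\cdot10^7T-7.66983\cdot10^7$. On
$[\pi,3.5]$ we have $c_6X^2>34000$, and for $T\ge3.5$ we have $c_6X^2>-19000$.
In both cases the right side exceeds $2\cdot10^5$, so
$DF_->p\e^{2T}+2\cdot10^5$. On $[\pi,T_0]$ the function $p\e^{2T}$ increases
from a value above $-1.8\cdot10^5$. Since $0<D<1$, the bound for $F_-$
follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:g}]
By \eqref{eq:laplace} and \eqref{eq:zero}, both $g$ and $\widehat g$ decay
exponentially. Both are therefore real analytic, and we may continue
\eqref{eq:laplace} in $m$. We have $F_--p\e^{2T}=O(T)$ as $T\to\infty$. So for
$m>0$, $m\ne2$, the second integral continues to
\[
 \int_0^{T_0}F_-\e^{-mT}\dd T
 +\int_{T_0}^\infty(F_--p\e^{2T})\e^{-mT}\dd T
 +\frac{p_1\e^{(2-m)T_0}}{(m-2)^2}.
\]
This is positive by Lemma~\ref{lem:kernel}. By continuity, $\widehat g\ge0$.

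Similarly $H-T+\sigma=O(T\e^{-2T})$, and for $\eps>-2$ we get
\begin{multline}\label{eq:continued}
 G(4+\eps)=S(\eps)\Bigl[\e^{-\pi\eps}\bigl(1-(\sigma-\pi)\eps\bigr)
 +\eps^2\int_0^\pi H\e^{-\eps T}\dd T\\
 +\eps^2\int_\pi^\infty(H-T+\sigma)\e^{-\eps T}\dd T\Bigr].
\end{multline}
By \eqref{eq:large}, the last integral is at most
$\e^{-\pi\eps}\bigl(1.282/(2+\eps)+1.728/(2+\eps)^2\bigr)$.

The right side of \eqref{eq:small} increases on $(0,\pi]$. At
$T=2,\,2.25,\,2.5,\,2.75,\,3$ it exceeds $0.07,\,0.149,\,0.251,\,0.356,\,0.439$,
respectively. Let $\chi\le-H$ be the resulting step function on $[2,\pi]$.
Then $\int\chi=0.268\ldots$ and $\int(\pi-T)\chi=0.106\ldots$. For
$\eps\ge-3/4$ it follows that
\[
 -\e^{\pi\eps}\int_0^\pi H\e^{-\eps T}\dd T
 \ge\int_2^\pi\chi(T)\bigl(1+(\pi-T)\eps\bigr)\dd T\ge0.26+0.1\eps.
\]
Inserting these two estimates in \eqref{eq:continued} proves
\eqref{eq:majorant}.
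\end{proof}

\section{Comparison of the two weights}\label{sec:compare}

\begin{proposition}\label{prop:compare}
For $m\ge5$ one has $G(m)\le0$, with equality only at even integers. For
$13/4\le m<5$ one has $G(m)\le w(m)$, with equality only at $m=4$. For
$13/4\le m\le3.8$ one has $G(m)<w(m)-0.03$.
\end{proposition}

\begin{proof}
Write $m=4+\eps$, and recall that $G(4)=w(4)=1$. The function $c$ is convex
and decreasing, with
\[
 c(-3/4)<1.947,\qquad c(0)=0.813,\qquad c(0.7)<0.382,\qquad c(2)<0.
\]
The product formula for the sine gives $S(\eps)\le\e^{-\pi^2\eps^2/12}$ for
$|\eps|<2$.

\smallskip
\emph{Norms greater than $4$.} For $0<\eps<1$, write $w=uv(2-k)$ with
$k=u(46+v^2)/(47v)$, and put $\nu=\frac56+\frac5{47}$. Taylor's formula and
the bound $v^2-1\le-5\eps+\frac{105}8\eps^2$ give
\begin{equation}\label{eq:k}
 k\le\exp(-\nu\eps-1.69\eps^2-\eps^3).
\end{equation}
In particular $w>0$.

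On $[0.7,2]$, convexity gives $c\le0.3(2-\eps)$. Thus $\eps c\le0.3$ for all
$\eps\ge0.7$, and there $P/\eps\le10/7-1.752+0.3<0$. By
\eqref{eq:majorant}, this proves all the assertions for $m\ge4.7$.

Let $0<\eps\le0.7$ and $b=10/7$. From $c\le0.813-0.61\eps$ we get
\[
 P\le(1-b\eps)\bigl(1-(\sigma-\pi-b)\eps+0.351\eps^2\bigr).
\]
Also $\log v\ge-\frac52\eps+0.276\eps^2$. Hence
\[
 \frac G{uv}\le\rho:=\frac{1-b\eps}{(1-\eps)^{10/3}}
 \exp\bigl(-(\sigma-b-\tfrac52)\eps-0.74\eps^2\bigr),
\]
and it suffices to show that $\rho+k<2$. For $\eps\le1/2$,
\[
 \log\rho=\nu\eps-0.74\eps^2+\sum_{n\ge2}\frac{10/3-b^n}n\eps^n
 \le\nu\eps+(0.647+0.14\eps-0.74)\eps^2<\nu\eps.
\]
The power series of $(-\log(2-\e^{\nu\eps})-\nu\eps)/\eps^2$ has positive
coefficients. On $[0,1/2]$ it therefore lies below its chord, and so below
$0.884+1.81\eps<1.69+\eps$. By \eqref{eq:k}, $k<2-\e^{\nu\eps}<2-\rho$.
For $1/2\le\eps\le0.7$, the fraction in $\rho$ is largest at $\eps=4/7$, where
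it is less than $3.1$, and the exponential is less than $0.514$. Thus
$\rho<1.6$, while \eqref{eq:k} gives $k<0.37$.

\smallskip
\emph{Norms less than $4$.} Let $\eta=-\eps\in(0,3/4]$. We compare both
functions with
\[
 J:=\exp(\sigma\eta-0.95\eta^2).
\]
Put $z=(\sigma-\pi)\eta-0.128\eta^2\ge1.656\eta$. Since
$c(-\eta)\le0.813+1.512\eta$, the exponential series through degree four gives
\[
 \e^z-P(-\eta)\ge\eta^2(0.43-0.756\eta+0.313\eta^2)>0.
\]
As $0.128+\pi^2/12>0.95$, we obtain $G<J$ from \eqref{eq:majorant}.

For $\eta\le1/5$, write $w=v^2(1-Y)$, where
\[
 Y=(u/v-1)^2+(u/v)^2(v^2-1)/47.
\]
Here $1\le u/v\le1+\frac56\eta$ and $v^2-1\le5\eta+19.8\eta^2$. Therefore
$Y\le\frac5{47}\eta+1.47\eta^2\le0.401\eta$, and
\[
 \log w\ge5\eta+\tfrac58\eta^2-Y-0.53Y^2\ge\sigma\eta-0.94\eta^2>\log J.
\]

For $1/5\le\eta\le3/4$, write
\[
 w-J=uv(2-Z),\qquad Z=\frac J{uv}+\frac{46u}{47v}+\frac{uv}{47}.
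\]
On each interval in the table below, differentiation in $\eta$ shows that the
first two terms of $Z$ are log-concave and the third is convex. Replace the
logarithms of the first two terms by their tangent lines at the listed point.
This gives a convex majorant of $Z$. Its endpoint values, rounded up, are as
follows.
\begin{center}
\begin{tabular}{@{}cccc@{}}
\toprule
interval&tangent point&left endpoint&right endpoint\\
\midrule
$[0.2,0.4]$&$0.25$&$1.981$&$1.964$\\
$[0.4,0.58]$&$0.5$&$1.943$&$1.981$\\
$[0.58,0.75]$&$0.7$&$1.989$&$1.975$\\
\bottomrule
\end{tabular}
\end{center}
Thus $Z<1.99$. Since $uv>3$ in this range, $w-J>0.03$.
\end{proof}

\section{Completion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Poisson summation over $L$, together with \eqref{eq:poisson} and
$\widehat g\ge0$, gives \eqref{eq:count}. Define $w_0=w-0.004$ on
$[13/4,3.76)$, $w_0=w$ on $[3.76,5)$, and $w_0=0$ on $[5,\infty)$.
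Propositions~\ref{prop:compare} and~\ref{prop:kissing} give
\[
 196560\le\sum_{x\in L\setminus\{0\}}G(|x|^2)
 \le\sum_{x\in L\setminus\{0\}}w_0(|x|^2)\le196560.
\]
The middle inequality holds term by term, so it is an equality for every $x$.
By Proposition~\ref{prop:compare}, every nonzero norm in $L$ is an even
integer at least $4$. Thus $L$ is an even unimodular lattice without vectors
of norm $2$. By Conway's characterization \cite[Chapter~12]{CS}, it is
isometric to $\Leech$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A rank-two lattice of minimal norm $\mu$ has determinant at least
$\frac34\mu^2$. The Leech lattice has minimal norm $4$ and contains two
minimal vectors with inner product $2$. Hence $d_2(\Leech)=12$.

Now let $L$ have covolume $1$ and $d_2(L)\ge12$. Then (ii) holds. Let $x$ be a
shortest nonzero vector, of norm $\mu$. The projection of $L$ to $x^\perp$ has
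covolume $\mu^{-1/2}$ and minimal norm at least $12/\mu$. Its center density
is therefore at least
\[
 (3/\mu)^{23/2}\mu^{1/2}=3^{23/2}\mu^{-11}.
\]
Cohn and Elkies \cite{CE} proved that every sphere packing in $\R^{23}$ has
center density less than $0.717$. Since $3^{23/2}(13/4)^{-11}>0.718$, we get
$\mu>13/4$. So (i) holds, and Theorem~\ref{thm:local} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
For covolume $1$ one has $d_{22}(L)=d_2(L^*)$, and $\Leech$ is self-dual. This
proves the first assertion. The second follows from Theorem~\ref{thm:main},
since a rank-two lattice of determinant less than $12$ has minimal norm less
than $4$.
\end{proof}

\section{Reproducibility and relation to previous work}

The numerical steps above consist of products of power series through degree
nine and finitely many evaluations of elementary functions. They were carried
out without software. As a check on the coefficients, one can evaluate the
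truncations of \eqref{eq:infinity} and \eqref{eq:zero} at $T=\pi$. They give
$-0.4819$ and $-0.4824$ for $\Delta^2F_+$, and $0.2843$ and $0.2848$ for
$\Delta^2F_-$, well within the tail bounds. The Cohn--Elkies bound in dimension
$23$ is computer assisted. It is used only to pass from
Theorem~\ref{thm:local} to Theorem~\ref{thm:main}.

The plan of comparing a Poisson lower bound for the number of short vectors
with a spherical-code upper bound comes from Cohn and Kumar \cite{CK}. They
apply it to vectors whose lengths are already known to be extremely close to
$2$. The family $a_2-Cb_2$ and its explicit kernels are due to Zhang and Yang
\cite{ZY}, who build on \cite{CKMRV22}. Subtracting the growing term of $F_-$
to treat low frequencies follows \cite{CKMRV17}.

At norm $4$, our kernel is the antipodal form of the kissing polynomial of
Levenshtein and of Odlyzko and Sloane; see \cite[Chapter~13]{CS}. Kernels
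depending on a size parameter appear in \cite{LOV}. Combinations of Poisson
summation with bounds on the number of short vectors appear there and in
\cite{Zubrilina}. Symmetrization over triples underlies the three-point bounds
of \cite{BV,CLS}. The new ingredients here are Lemma~\ref{lem:triangle} and
the weights that make the two counts meet exactly.

Design methods give local optimality criteria for Rankin's invariants
\cite{BCN}, whereas Theorem~\ref{thm:main} is global. Our argument uses the
central symmetry of a lattice, and it does not determine $\gamma_{24,k}$ for
$3\le k\le21$.

\end{document}
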